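\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\slice}{sl}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\FR}{FillRad}

\title{Riemannian manifolds of dimension at least three\\ can be sliced into short curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed Riemannian manifold $M$ of dimension $n\ge3$ admits a map to an $(n-1)$-dimensional polyhedron all of whose fibers are graphs of length at most $C_n\vol(M)^{1/n}$. The same holds with $\diam(M)$ in place of $\vol(M)^{1/n}$. This answers a question of Nabutovsky, Rotman, and Sabourau in these dimensions, and it upgrades Guth's bound on the diameters of fibers to a bound on their lengths.

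For orientable $M$ we also bound these lengths by the filling radius. It follows that the filling radius and the Urysohn $(n-1)$-width agree up to a dimensional factor. The filling radius bound fails for non-orientable manifolds and for surfaces.
\end{abstract}

\section{Introduction}

Can every closed Riemannian manifold of small volume be cut into disjoint short curves? Let $M$ be closed and connected, of dimension $n$. A \emph{slicing} of $M$ is a map $f:M\to T$ to a finite $(n-1)$-dimensional polyhedron that is piecewise linear (PL) for some smooth triangulation of $M$, and whose fibers are finite graphs. We ask whether the min-max value
\[
 \slice(M)=\inf_{f}\ \sup_{y\in T}\ \length f^{-1}(y)
\]
is bounded by a dimensional multiple of $\vol(M)^{1/n}$. The infimum is taken over all slicings.

Two known theorems come close. The first measures fibers by their diameter. The \emph{Urysohn width} $\UW(M)$ is the infimum of those $r$ for which some continuous map from $M$ to an $(n-1)$-dimensional polyhedron has all fibers of diameter less than $r$. L.~Guth proved that there is $\varepsilon_n>0$ such that
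\begin{equation}\label{eq:Guth}
 \UW(M)\le R\quad\text{if every ball of radius $R$ in $M$ has volume at most }\varepsilon_nR^n
\end{equation}
\cite{Guth17}; see also \cite{Papasoglu}. A fiber of small diameter can still be very long.

The second theorem, due to A.~Nabutovsky, R.~Rotman, and S.~Sabourau \cite{NRS}, gives short curves but lets them overlap. They construct a pseudomanifold $N$, a map $\varphi:N\to M$ of degree one, and a map $h:N\to T$ whose fibers are graphs with short images under $\varphi$. The lengths are bounded by a dimensional multiple of each of $\vol(M)^{1/n}$, $\diam(M)$, and the filling radius of $M$. At the end of \cite[Section~1.1]{NRS} they ask whether these estimates survive when $\varphi$ is required to be a diffeomorphism, so that the curves are disjoint. They point out that a positive answer for surfaces would solve Bers' pants decomposition problem.

We settle their question in every dimension $n\ge3$. The filling radius is treated in Theorem~\ref{thm:FillRad}. Throughout, $C_n$ denotes a constant that depends only on $n$.

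\begin{theorem}[Main result]\label{thm:Main}
Every closed Riemannian manifold $M$ of dimension $n\ge3$ satisfies $\slice(M)\le C_n\UW(M)$. In particular,
\[
 \slice(M)\le C_n\vol(M)^{1/n}\qquad\text{and}\qquad \slice(M)\le C_n\diam(M).
\]
\end{theorem}

\begin{remark}\label{rem:Converse}
The theorem bounds every fiber, including the singular ones. It is optimal up to the constant, because $\UW(M)\le\slice(M)$. Indeed, the connected components of the fibers of a slicing again form an $(n-1)$-dimensional polyhedron, and the diameter of a connected graph is at most its length. By \eqref{eq:Guth}, we also get $\slice(M)\le C_nR$ whenever all balls of radius $R$ have volume at most $\varepsilon_nR^n$.
\end{remark}

\subsection{Slicings over Euclidean space}

Earlier bounds on the lengths of fibers concern maps to $\R^{n-1}$, and they need hypotheses on the topology or the curvature. Y.~Liokumovich proved that every Riemannian 2-sphere of area $A$ carries a function whose level sets have length at most $52\sqrt A$ \cite{Liokumovich}. Liokumovich and X.~Zhou obtained a volume bound for 3-manifolds of positive Ricci curvature \cite{LZ}. Guth asked whether every Riemannian 3-torus maps to $\R^2$ with fibers of length at most $C\vol^{1/3}$ \cite[Naive Conjecture~4]{Guth10}.

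No such bound holds for all 3-manifolds. J.~Zung constructed 3-manifolds of arbitrarily large volume $V$ on which every piecewise smooth map to $\R^2$ has a fiber of length at least $c_\varepsilon V^{1-\varepsilon}$ \cite{Zung}. Theorem~\ref{thm:Main} shows that the bound does hold, for all manifolds, if the components of a fiber are measured separately.

\begin{corollary}
Every closed Riemannian manifold $M$ of dimension $n\ge3$ admits a PL map to $\R^{n-1}$ such that each connected component of each fiber is a graph of length at most $C_n\vol(M)^{1/n}$.
\end{corollary}

To see this, compose a slicing $f:M\to T$ with a finite-to-one PL map $T\to\R^{n-1}$. Each fiber of the composition is a finite disjoint union of fibers of $f$.

\subsection{Comparing our construction to spheres that are hard to sweep out}

O.~Alshawa and H.\,Y.~Cheng constructed 3-spheres of small volume and diameter in which every sweepout by free loops contains a long loop \cite{AC}. Building on work of D.~Burago and S.~Ivanov \cite{BI} and of P.~Glynn-Adey and Z.~Zhu \cite{GZ}, they link two solid tori $D\times S^1$, make the circle short and the disk complicated, and shrink the rest of the sphere.

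Our construction for an arbitrary manifold resembles this design in three ways. The circles of a solid torus stay short however complicated its base is. From dimension three on, solid tori can link instead of crossing. Finally, the region left between them can be made too small to affect any measurement. In \cite{AC} the linking rules out a single sweepout by short loops. It does no harm to a slicing, in which each solid torus may project to a cell of its own. Since our metric is given, we shrink the leftover region by changing the map.

Several of our ingredients are borrowed. Joining preimages of opposite signs by tubes goes back to H.~Hopf. Moving a topological defect along a path is familiar from obstruction theory and from the dipoles of \cite{BCL}. Assigning nearby points of $M$ to the cells of a filling is M.~Gromov's method \cite{Gromov}, which is also used in \cite{NRS}. Rounding real coefficients to integers at bounded cost appears in quantitative topology, for example in \cite{CDMW}.

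\subsection{The filling radius}

Embed $M$ in $L^\infty(M)$ by $x\mapsto d(x,\cdot)$. The \emph{filling radius} $\FR(M)$ is the infimum of those $r$ for which the fundamental class of $M$ vanishes in the $r$-neighbourhood of $M$. The coefficients are $\Z$ if $M$ is orientable and $\Z_2$ otherwise. Gromov showed that $2\FR(M)\le\UW(M)$ \cite[Appendix~1]{Gromov}. Our method reverses this inequality up to a constant.

\begin{theorem}\label{thm:FillRad}
Let $n\ge3$.
\begin{enumerate}
\item Every closed orientable Riemannian $n$-manifold satisfies
\[
 2\FR(M)\le\UW(M)\le\slice(M)\le C_n\FR(M).
\]
\item The ratio $\slice/\FR$ is unbounded on closed non-orientable Riemannian $n$-manifolds.
\item The ratios $\slice/\diam$ and $\slice/\FR$ are unbounded on closed orientable surfaces.
\end{enumerate}
\end{theorem}

Part (3) is a short consequence of known results on random surfaces. Of the inequalities asked about in \cite{NRS}, only the area bound for surfaces is left undecided here.

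\section{The Construction of our Solid Tori}\label{sec:Construction}

Let $n\ge3$. We call a PL map from a compact polyhedron to a Euclidean space \emph{thin} if its image has dimension at most $n-1$ and its fibers have dimension at most $1$. Thinness can be checked separately on finitely many subpolyhedra that cover the domain. A thin map on $M$ is a slicing over its image. If it is simplicial, the preimages of the open $(n-1)$-simplices form a dense union of open solid tori $\R^{n-1}\times S^1$.

We write $q_\#$ for the map that a PL map $q$ induces on integral polyhedral chains. Our first lemma builds the parts of the solid tori that lie in one simplex. It is the step that fails for surfaces.

\begin{lemma}\label{lem:Tubes}
Let $s$ be an oriented $n$-simplex, and let $q:\partial s\to\R^K$ be a finite-to-one PL map with $q_\#\partial s=0$. Then $q$ extends to a thin map $F:s\to\R^K\times\R^n$.
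\end{lemma}

\begin{proof}
We use standard facts about PL balls, collars, and regular neighbourhoods from \cite{RS}. Triangulate $\partial s$ and $T=q(\partial s)$ so that $q$ is simplicial. Then $q$ is injective on each simplex. Let $T_0$ be the $(n-2)$-skeleton of $T$.

\emph{The collar.} Choose a collar $\partial s\times[0,1]$ of $\partial s=\partial s\times\{0\}$. For each $(n-1)$-simplex $\alpha$ of $\partial s$, choose a PL homeomorphism $k_\alpha$ of $\alpha\times[0,1]$ that equals $(x,t)\mapsto(x,t/2)$ on $(\alpha\times\{0\})\cup(\partial\alpha\times[0,1])$. It is obtained by extending first over the remaining face and then over the interior. On $\alpha\times[0,1]$ put $F=q\circ\mathrm{pr}_1\circ k_\alpha$. These maps are thin. They equal $q\circ\mathrm{pr}_1$ on $\partial\alpha\times[0,1]$, so they fit together.

Let $s'$ be the ball inside the collar. The balls $\alpha'=k_\alpha^{-1}(\alpha\times\{1\})$ in $\partial s'$ are pairwise disjoint. The map $F$ sends $\alpha'$ homeomorphically onto $q(\alpha)$, with the same orientation sign as $q|_\alpha$. It sends the rest of $\partial s'$ into $T_0$.

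\emph{The tubes.} Since $q_\#\partial s=0$, the balls $\alpha'$ over each $(n-1)$-simplex $\tau$ of $T$ can be grouped into pairs with opposite signs. Join the two balls of each pair by a properly embedded PL arc in $s'$. As $n\ge3$, the arcs can be chosen disjoint. Thicken them to disjoint tubes that meet $\partial s'$ exactly in the balls $\alpha'$.

The product structure of a tube identifies its two ends, reversing the orientation of $\partial s'$. The identification given by $F$ does the same. Every orientation-preserving PL homeomorphism of a ball is PL isotopic to the identity. We may therefore parametrize the tube as $\tau\times[0,1]$ so that $F$ is the projection to $\tau$ at both ends. Define $F$ on the whole tube to be this projection.

\emph{The remainder.} The closure $W$ of the complement of the tubes in $s'$ is a compact PL manifold. The map $F$ sends $\partial W$ into $T_0$ with fibers of dimension at most $1$. Let $E=\{0\}\times\{1\}\times\R^{n-1}\subset\R^K\times\R^n$, and choose $\psi:T_0\to E$ linear and injective on each simplex. Order the vertices of $T_0$ and give $T_0\times[0,1]$ the usual prism triangulation. Define a simplexwise linear map $h:T_0\times[0,1]\to\R^K\times\R^n$ by $h(v,0)=v$ and $h(v,1)=\psi(v)$. The affine spaces $\R^K$ and $E$ are skew, so $h$ is injective on each simplex. Hence $(x,t)\mapsto h(F(x),t)$ is a thin extension of $F$ over a collar $\partial W\times[0,1]$ in $W$.

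Let $W'$ be the closure of the rest of $W$. Its boundary is mapped into $E$ with fibers of dimension at most $1$. Triangulate $W'$ so that $\partial W'$ is a full subcomplex on which $F$ is simplexwise linear. Send the interior vertices to generic points of $E$ and extend linearly. If an $n$-simplex meets $\partial W'$ in a $j$-dimensional face, then the image of that face has dimension at least $j-1$. The other $n-j$ vertices raise the dimension to $n-1$. An $n$-simplex that misses $\partial W'$ also has an image of dimension $n-1$. Thus $F$ is thin on $W'$.
\end{proof}

We have no control over the fibers in this lemma. The tubes may be heavily linked, and $W$ may be complicated. We now shrink all of this into a tiny ball.

\begin{lemma}\label{lem:Shrink}
Suppose that the simplex $s$ in Lemma~\ref{lem:Tubes} is regular with unit edges. For every $\varepsilon>0$, the extension can be chosen so that
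\[
 \length F^{-1}(y)\le\#q^{-1}(y)+\varepsilon\qquad\text{for all }y.
\]
\end{lemma}

\begin{proof}
Let $F_0$ be any thin extension. It is linear on finitely many simplices, and a fiber meets each of them in at most a segment. So its fibers have length at most some $L<\infty$. Put the center of $s$ at the origin, choose $\lambda\in(0,1)$ with $\lambda L<\varepsilon$, and set $F(\lambda x)=F_0(x)$ for $x\in s$.

Order the $n+1$ vertices of $s$ and give $\partial s\times[0,1]$ the prism triangulation. The simplexwise linear map with $(v,0)\mapsto v$ and $(v,1)\mapsto\lambda v$ identifies $\partial s\times[0,1]$ with the shell between $\partial s$ and $\lambda\partial s$. In each top-dimensional simplex, its derivative in the $[0,1]$ direction is $(\lambda-1)v$ for some vertex $v$. So each arc $\{x\}\times[0,1]$ has length at most $1$ in $s$. Define $F(x,t)=q(x)$ on the shell.
\end{proof}

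To meet the hypothesis $q_\#\partial s=0$, we will add spheres to the images of faces.

\begin{lemma}\label{lem:Bubble}
Let $b\subset\R^K$ be an oriented $(n-1)$-simplex, and let $S\subset\R^K$ be the boundary of a convex $n$-polytope, with either orientation. There is a PL map $u:b\to\R^K\times\R^{n-1}$ with the following properties.
\begin{enumerate}
\item It is the inclusion on $\partial b$, and $u_\#b=b+S$.
\item A point $y\in\R^K$ has at most $2\cdot\mathbf 1_b(y)+2\cdot\mathbf 1_S(y)$ preimages. Any other point has at most four.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $(n-2)$-simplices $J$ and $J'$ in the interiors of $b$ and of a facet of $S$, and identify them affinely. Cut $b$ open along $J$ and $S$ open along $J'$. This gives an annulus and a ball, and each has a new boundary component that is the double $DJ$ of $J$. Join these components by a cylinder $DJ\times[0,1]$. The result is a PL ball, which we identify with $b$ relative to $\partial b$. Exchanging the two sides of the cut $J'$ reverses the orientation induced on $S$, so we can arrange the required one.

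On the annulus and the ball, let $u$ close up the cuts. Let $J''$ be the simplex spanned by the basis vectors of the factor $\R^{n-1}$. Form a band from two simplexwise linear prisms, one from $J$ to $J''$ and one from $J''$ to $J'$. Each prism is embedded, since its vertices are affinely independent, and the band meets $\R^K$ only at its ends. On the cylinder, let $u$ fold $DJ\times[0,1]$ onto $J\times[0,1]$ and then map it onto this band. The two sheets have opposite orientations, so they cancel in $u_\#b$.
\end{proof}

\section{Plan of the Proof of Theorem~\ref{thm:Main}}\label{sec:Plan}

We first fix some notation. We write $a\lesssim b$ for $a\le C_nb$. Given $r>\UW(M)$, we want to show that $\slice(M)\lesssim r$. This inequality is scale invariant. So we enlarge $M$ and $r$ together until $r\ge1$, the sectional curvatures lie in $[-1,1]$, and the injectivity radius is at least $1$.

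Such a manifold has a smooth triangulation for which its metric is $C_n$-bilipschitz to the metric in which all simplices are regular with unit edges \cite{BDG,Bowditch}; see also \cite[Section~1]{ABG}. Fix this triangulation and orient its simplices arbitrarily. By volume comparison, each unit ball meets $\lesssim1$ simplices.

The \emph{dual graph} $G$ has a vertex for each $n$-simplex and an edge for each $(n-1)$-simplex. The $n$-simplices that meet a geodesic of length $\ell$ span a connected subgraph of $G$ with $\lesssim1+\ell$ vertices. So simplices at distance $\lesssim r$ in $M$ are at distance $\lesssim r$ in $G$.

By Lemma~\ref{lem:Shrink}, it is enough to find a PL map $q$ on the $(n-1)$-skeleton of $M$ that is at most $C_nr$-to-one and has no \emph{defect} $q_\#\partial s$ at any $n$-simplex $s$. An embedding is one-to-one, but it has a defect at every $s$. Adding a sphere $S$ to a face moves the defect $S$ from one simplex to its neighbour. Moving it along a path of length $\ell$ in $G$ gives each point of $S$ at most $2\ell$ new preimages.

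Now suppose that $M$ bounds a chain in a complex $Y$, and that each cell of $Y$ has a position in $M$, with incident cells at distance $\lesssim r$. For each $(n+1)$-cell $\Delta$ of the chain, place the spheres $\partial\sigma$ of all its facets $\sigma$ at the position of $\Delta$. This changes no defect, because $\partial\partial\Delta=0$. The copies of each $\partial\sigma$ can then be cancelled along paths of length $\lesssim r$. To keep the number of preimages small, we need bounds depending only on $n$ for the coefficients of the chain and for the number of cells at each point of $Y$. Lemmas~\ref{lem:Rounding} and~\ref{lem:Complex} provide them.

Since $M$ need not be orientable, we keep track of signs as follows. A \emph{ball} $B$ of radius $R$ in $G$ is the full subgraph on the vertices within distance $R$ of a given vertex. Let $A(B)$ be the group of integral $n$-cochains on $M$ supported on the vertices of $B$, modulo the coboundaries of $(n-1)$-cochains supported on the edges of $B$. Write $s^*$ for the cochain dual to a simplex $s$. An edge $e$ between $s$ and $s'$ has $\delta e^*=\pm s^*\pm s'^*$. So $A(B)$ is generated by the class of any vertex. It is $\Z$ if the simplices of $B$ can be oriented coherently across the edges of $B$, and $\Z_2$ otherwise.

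\begin{definition}
An \emph{anchored complex} of radius $R$ is a finite complex $Y$ of convex polytopes in a Euclidean space that contains $M$ as a subcomplex, together with a ball $B_\sigma\subset G$ of radius at most $R$ for each cell $\sigma$. We require that $B_{\sigma'}\subset B_\sigma$ whenever $\sigma$ is a face of $\sigma'$, and that $s\in B_s$ for each $n$-simplex $s$ of $M$. The \emph{degree} of $Y$ is the largest number of cells that contain a common point.
\end{definition}

The groups $C_j(Y;A)=\bigoplus_{\dim\sigma=j}A(B_\sigma)$ form a chain complex. Its boundary map is given by the incidence numbers $[\sigma':\sigma]$ and the inclusions of balls. For an $n$-cell $\sigma$, let $z_\sigma=\sigma^*$ if $\sigma$ lies in $M$, and let $z_\sigma=0$ otherwise. These cochains define a chain $z\in C_n(Y;A)$. We say that $Y$ \emph{fills} $M$ if $z$ is a boundary. If $M$ is oriented, evaluation on its fundamental cycle identifies every $A(B)$ with $\Z$. In that case $Y$ fills $M$ exactly when $[M]=0$ in $H_n(Y;\Z)$.

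\begin{proposition}\label{prop:Slicing}
If an anchored complex of radius $R$ and degree $D$ fills $M$, then $\slice(M)\lesssim D^3(R+1)$.
\end{proposition}

We will prove this proposition and then construct such a complex with $D\lesssim1$ and $R\lesssim r$.

\section{Main Result}\label{sec:Main}

Write $\|\cdot\|$ for the $\ell^1$-norm of a cochain. For $a\in A(B)$, let $|a|$ be the least norm of a representative. We begin with the cost of cancelling defects inside one ball.

\begin{lemma}\label{lem:Transport}
Let $B\subset G$ be a ball of radius $R$, and let $\nu$ be an $n$-cochain supported on $B$ that represents zero in $A(B)$. Then $\nu=\delta\gamma$ for an integral cochain $\gamma$ with $\|\gamma\|\le(2R+1)\|\nu\|$.
\end{lemma}

\begin{proof}
Choose a spanning tree of $B$ made of shortest paths to the center $s_0$. Orient the $n$-simplices of $B$ coherently along the tree. Moving each unit of $\nu$ to the center gives $\nu=ms_0^*+\delta\gamma_0$, with $|m|\le\|\nu\|$ and $\|\gamma_0\|\le R\|\nu\|$. If $A(B)=\Z$, then $m=0$.

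Otherwise $m$ is even, and the orientations fail to be coherent across some edge of $B$. This edge and the two paths from its ends to $s_0$ give a cochain $\gamma_1$ with $\delta\gamma_1=2s_0^*$ and $\|\gamma_1\|\le2R+1$. Take $\gamma=\gamma_0+\frac m2\gamma_1$.
\end{proof}

Next we remove large coefficients by spreading a filling over many parallel copies of $Y$.

\begin{lemma}\label{lem:Rounding}
Suppose that an anchored complex $Y$ of radius $R$ and degree $D$ fills $M$. Then there is an anchored complex $Y'$ of radius $R$ and degree at most $3D$, and a chain $c'\in C_{n+1}(Y';A)$, such that $\partial c'=z$ and $|c'_\Delta|\le D+1$ for all $\Delta$.
\end{lemma}

\begin{proof}
Let $\partial c=z$. Write $c_\Delta=m_\Delta a_\Delta$, where $m_\Delta\in\Z$ and $a_\Delta$ is the class of a vertex of $B_\Delta$. Choose an integer $Q\ge\max_\Delta|m_\Delta|$ with $Q\ge1$, and define chains $c^i$ by
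\[
 c^i_\Delta=\big\lfloor(1-i/Q)\,m_\Delta\big\rfloor\,a_\Delta,\qquad 0\le i\le Q.
\]
Then $c^0=c$, $c^Q=0$, and $|c^i_\Delta-c^{i+1}_\Delta|\le1$.

We claim that $|(\partial c^i)_\sigma|\le D+1$ for every $n$-cell $\sigma$. This is clear if $A(B_\sigma)=\Z_2$. If $A(B_\sigma)=\Z$, then $a_\Delta$ maps to $\pm1$ for each of the at most $D$ cells $\Delta\supset\sigma$. So $(\partial c^i)_\sigma$ differs from the real number $(1-i/Q)(\partial c)_\sigma$ by at most $D$. The claim follows because $|(\partial c)_\sigma|\le1$.

Divide $[0,Q]$ into unit intervals, and let $Y'=[0,Q]\times Y$ with the product cells. Identify $M$ with $\{0\}\times M$, and assign $B_\sigma$ to each cell whose second factor is $\sigma$. Put
\begin{align*}
 c'&=\{0\}\times c+\partial\sum_{i=0}^{Q-1}[i,i+1]\times c^{i+1}\\
 &=\sum_{i=0}^{Q-1}\Big(\{i\}\times(c^i-c^{i+1})-[i,i+1]\times\partial c^{i+1}\Big).
\end{align*}
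The first line shows that $\partial c'=z$, and the second bounds the coefficients.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Slicing}]
Take $Y'\subset\R^K$ and $c'$ from Lemma~\ref{lem:Rounding}. Represent each $c'_\Delta$ by a cochain $\mu_\Delta$ supported on $B_\Delta$, with $\|\mu_\Delta\|\le D+1$. For each $n$-cell $\sigma$ of $Y'$, the cochain $z_\sigma-\sum_\Delta[\Delta:\sigma]\mu_\Delta$ has norm $\lesssim D^2$ and represents zero in $A(B_\sigma)$. Lemma~\ref{lem:Transport} gives $(n-1)$-cochains $\gamma_\sigma$ on $M$ with
\begin{equation}\label{eq:Paths}
 \delta\gamma_\sigma=z_\sigma-\sum_\Delta[\Delta:\sigma]\,\mu_\Delta,
 \qquad \|\gamma_\sigma\|\lesssim D^2(R+1).
\end{equation}

Start with the inclusion of the $(n-1)$-skeleton of $M$ in $\R^K$. For each $(n-1)$-simplex $e$ of $M$ and each $n$-cell $\sigma$ of $Y'$, choose $|\gamma_\sigma(e)|$ small $(n-1)$-simplices in the interior of $e$. Take all of these small simplices pairwise disjoint. On each of them apply Lemma~\ref{lem:Bubble} with $S=-\operatorname{sign}(\gamma_\sigma(e))\,\partial\sigma$, using $n-1$ new coordinates each time. The resulting PL map $q$ satisfies
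\[
 q_\#e=e-\sum_\sigma\gamma_\sigma(e)\,\partial\sigma.
\]
For every $n$-simplex $s$ of $M$, equation \eqref{eq:Paths} now gives
\[
 q_\#\partial s=\partial s-\sum_\sigma(\delta\gamma_\sigma)(s)\,\partial\sigma
 =\partial s-\partial s+\sum_\Delta\mu_\Delta(s)\,\partial\partial\Delta=0.
\]
A point outside $\R^K$ is reached by at most one of the modifications. A point of $\R^K$ lies in at most one of the small simplices and in at most $3D$ cells of $Y'$. Hence every point $y$ satisfies
\[
 \#q^{-1}(y)\le4+2\sum_{\sigma\ni y}\|\gamma_\sigma\|\lesssim D^3(R+1).
\]

Extend $q$ over each $n$-simplex by Lemma~\ref{lem:Shrink}, with $\varepsilon$ equal to the reciprocal of the number of $n$-simplices. This gives a thin map $f$ on $M$. Each point of $M$ lies in $\lesssim1$ simplices, so
\[
 \length f^{-1}(y)\lesssim\sum_s\big(\#(q^{-1}(y)\cap\partial s)+\varepsilon\big)\lesssim\#q^{-1}(y)+1\lesssim D^3(R+1).\qedhere
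\]
\end{proof}

It remains to find a filling of bounded degree. We use a cubical grid in $\R^{2n+3}$, whose degree does not depend on its mesh. By a \emph{cube} we mean a closed top-dimensional cell of the grid. A \emph{cubical model} of $M$ consists of a finite union $X$ of cubes, a continuous injection $\iota:M\to X$, and a point $x_\beta\in M$ for each cell $\beta$ of $X$, such that for every cube $\square$ of $X$:
\begin{enumerate}
\item[(a)] the simplices $\tau$ of $M$ with $\iota(\tau)\cap\square\ne\emptyset$ have a common vertex;
\item[(b)] $d(x_\beta,x_{\beta'})\le3r$ for all faces $\beta,\beta'$ of $\square$;
\item[(c)] $d(x_\beta,x)\le3r$ whenever $\beta$ is a face of $\square$ and $\iota(x)\in\square$.
\end{enumerate}
For a fixed injection $\iota$, condition (a) holds for every sufficiently fine grid, by compactness.

\begin{lemma}\label{lem:Complex}
Given a cubical model, there is a finite complex $Y$ of convex polytopes that contains $M$ and $X$ as disjoint subcomplexes, with a point $x_\sigma\in M$ for each cell $\sigma$. This point is the given one for a cell of $X$, and it is the barycenter for a simplex of $M$. Moreover:
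\begin{enumerate}
\item $Y$ has degree $\lesssim1$;
\item $d(x_\sigma,x_{\sigma'})\lesssim r$ whenever $\sigma$ is a face of $\sigma'$;
\item there is a homotopy $H_t:M\to Y$ from the inclusion to $\iota$, such that each $H_t(x)$ lies in a cell $\sigma$ with $d(x_\sigma,x)\lesssim r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega\supset X$ be a box made of cubes, and let $v*M$ be the simplicial cone over $M$ with apex $v$. Define a subcomplex of $(v*M)\times\Omega$ by
\[
 Y=(M\times\Omega)\ \cup\ (\{v\}\times X)\ \cup\bigcup_{\iota(\tau)\cap\square\ne\emptyset}(v*\tau)\times\square,
\]
where $\tau$ ranges over the simplices of $M$ and $\square$ over the cubes of $X$. Identify $X$ with $\{v\}\times X$, and identify $M$ with $M\times\{a\}$ for a vertex $a$ of $\Omega$. If the first factor of a cell $\sigma$ is $\tau$ or $v*\tau$, let $x_\sigma$ be the barycenter of $\tau$.

Every vertex of $v*M$ other than $v$ lies in $\lesssim1$ simplices. By (a), each cube is paired with $\lesssim1$ simplices in the last union. These two facts prove (1).

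Statement (2) is clear within $M\times\Omega$, and it follows from (b) within $X$. For the faces of a cell $(v*\tau)\times\square$ in the last union, condition (c) puts all the assigned points within $3r$ of $\tau$.

For (3), move $(x,a)$ in a straight line to $(x,\iota(x))$, and then along the cone to $(v,\iota(x))$. If $x\in\tau$, this path stays in cells of $Y$ whose first factor is $\tau$ or $v*\tau$.
\end{proof}

We anchor the $(n+1)$-skeleton of this complex as follows. Choose an $n$-simplex $s_\sigma$ of $M$ that contains $x_\sigma$. By (2), there is an integer $R\lesssim r$ that bounds the distance in $G$ from $s_\sigma$ to $s_{\sigma'}$ whenever $\sigma$ is a face of $\sigma'$. Let
\begin{equation}\label{eq:Anchors}
 B_\sigma=\text{the ball in $G$ with center $s_\sigma$ and radius $(n+2-\dim\sigma)R$}.
\end{equation}
These balls are nested as required, and they remain so if $R$ is increased.

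\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $r>\UW(M)$, normalized as in Section~\ref{sec:Plan}. Choose a map $\phi:M\to P$ to a finite $(n-1)$-dimensional polyhedron $P\subset\R^{2n+3}$ whose fibers have diameter less than $r$. By compactness, there is $\eta>0$ such that
\begin{equation}\label{eq:Close}
 |\phi(x)-\phi(x')|\le5\eta\quad\Longrightarrow\quad d(x,x')<r.
\end{equation}

Choose an embedding $\iota:M\to\R^{2n+3}$ within distance $\eta$ of $\phi$. Then choose a grid that satisfies (a) and whose cubes have diameter less than $\eta$. Let $X$ be the union of the cubes that meet the closed $\eta$-neighbourhood of $\phi(M)$. For each cell $\beta$ of $X$, choose $x_\beta$ so that $\phi(x_\beta)$ is within $2\eta$ of $\beta$. Condition (b) follows from \eqref{eq:Close}. So does the following statement, which implies (c):
\begin{equation}\label{eq:Near}
 d(x_\beta,x)<r\quad\text{if $\beta$ is a face of a cube that meets the closed $\eta$-ball about $\phi(x)$.}
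\end{equation}
We thus have a cubical model. Let $Y$ and $H$ be given by Lemma~\ref{lem:Complex}.

Since $\dim P\le n-1$, successive radial projections in the cells of the grid give a map $\theta$ from $P$ to the $(n-1)$-skeleton of the grid that keeps each point in the smallest cell containing it. Both $\iota(x)$ and $\theta(\phi(x))$ lie in the closed $\eta$-ball about $\phi(x)$. Continue $H$ along the segment between them. By \eqref{eq:Near}, it remains true that each $H_t(x)$ lies in a cell $\sigma$ with $d(x_\sigma,x)\lesssim r$. The extended homotopy $H:[0,1]\times M\to Y$ starts at the inclusion and ends in the $(n-1)$-skeleton of $Y$.

Apply cellular approximation to $H$ relative to $\{0\}\times M$. This can be done one cell at a time, keeping each closed cell of $[0,1]\times M$ inside the smallest subcomplex of $Y$ that contains its original image. The resulting map $H'$ still sends $\{1\}\times M$ into the $(n-1)$-skeleton. For each simplex $\tau$ of $M$, define the cellular chain $\Pi\tau=-H'_\#([0,1]\times\tau)$. Then
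\begin{equation}\label{eq:Homotopy}
 s=\partial\Pi s+\Pi\partial s\qquad\text{for every $n$-simplex $s$ of $M$.}
\end{equation}
If a cell $\sigma$ occurs in $\Pi\tau$, then $x_\sigma$ is at distance $\lesssim r$ from $\tau$. We may therefore choose $R\lesssim r$ in \eqref{eq:Anchors} so large that $B_\sigma$ contains every $n$-simplex containing $\tau$, whenever $\sigma$ occurs in $\Pi\tau$.

For an $(n+1)$-cell $\Delta$, let $\mu_\Delta(s)$ be the coefficient of $\Delta$ in $\Pi s$. For an $n$-cell $\sigma$, let $\kappa_\sigma(e)$ be the coefficient of $\sigma$ in $\Pi e$. By the choice of $R$, the $n$-cochain $\mu_\Delta$ is supported on the vertices of $B_\Delta$, and the $(n-1)$-cochain $\kappa_\sigma$ is supported on the edges of $B_\sigma$. Taking the coefficient of $\sigma$ in \eqref{eq:Homotopy} gives
\[
 z_\sigma=\sum_\Delta[\Delta:\sigma]\,\mu_\Delta+\delta\kappa_\sigma.
\]
So the classes of the $\mu_\Delta$ form a chain with boundary $z$. The $(n+1)$-skeleton of $Y$ is thus an anchored complex of degree $\lesssim1$ and radius $\lesssim r$ that fills $M$.

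Proposition~\ref{prop:Slicing} gives $\slice(M)\lesssim r$. As $r>\UW(M)$ was arbitrary, we obtain $\slice(M)\lesssim\UW(M)$. The volume bound now follows from \eqref{eq:Guth}. The diameter bound follows from $\UW(M)\le\diam(M)$.
\end{proof}

\section{The Filling Radius}

For the first part of Theorem~\ref{thm:FillRad} we only need a different cubical model. The other two parts are examples.

\begin{proof}[Proof of Theorem~\ref{thm:FillRad}]
\emph{Part (1).} By Gromov's inequality and Remark~\ref{rem:Converse}, only the last inequality needs proof. Let $r>\FR(M)$, and normalize as in Section~\ref{sec:Plan}. The fundamental cycle of $M$ bounds a finite singular chain in the open $r$-neighbourhood $O$ of $M$ in $L^\infty(M)$. Gluing its simplices and subdividing gives a finite polyhedron $P\supset M$ of dimension $n+1$ with $[M]=0$ in $H_n(P;\Z)$. It also gives a continuous map $k:P\to O$ that extends the embedding of $M$.

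Embed $P$ piecewise linearly in $\R^{2n+3}$, and let $\iota$ be the restriction to $M$. Extend $k$ over a neighbourhood of $P$ by a retraction. Choose a grid that satisfies (a), and let $X$ be the union of the cubes that meet $P$. We take the grid so fine that $k$ is defined on $X$ and sends each cube of $X$ to a set of diameter less than $r$. For each cell $\beta$ of $X$, choose $x_\beta\in M$ within distance $r$ of $k(\beta)$. The embedding of $M$ in $L^\infty(M)$ preserves distances, so (b) and (c) hold.

In the complex $Y$ of Lemma~\ref{lem:Complex}, the inclusion of $M$ is homotopic to $\iota$. Also $\iota_*[M]=0$ in $H_n(X;\Z)$, because $P\subset X$. So the $(n+1)$-skeleton of $Y$, anchored by \eqref{eq:Anchors}, fills $M$. Proposition~\ref{prop:Slicing} gives $\slice(M)\lesssim r$.

\medskip
\emph{Part (2).} Let $0<\varepsilon<10^{-3}$. Choose a finite $\varepsilon$-dense subset of the unit sphere $S^n\subset\R^{n+1}$, and let $o$ be one of its points. Take two copies of $S^n$, and remove from both a tiny ball about each chosen point. Join corresponding boundary spheres by tiny cylinders, using the identity at $o$ and a reflection at every other point. Smooth the metric and call the result $M$.

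The complement $M_0$ of the open cylinder at $o$ has an orientation that is the standard one on both sheets. It does not extend across that cylinder, so $M$ is non-orientable. Let $p:M\to S^n$ be the identity on each sheet and send each cylinder into the corresponding ball. If the balls and cylinders are small enough, then
\[
 \big|d(x,x')-d(p(x),p(x'))\big|\le3\varepsilon\qquad\text{for all }x,x'\in M.
\]
So the embedding of $M$ in $L^\infty(M)$ is within $3\varepsilon$ of the map $x\mapsto d(p(x),p(\cdot))$. This map factors through $p$, which has degree zero modulo $2$. The straight-line homotopy shows that $\FR(M)\le3\varepsilon$.

Suppose that $\UW(M)<1/100$. Choose a map $\phi$ from $M$ to an $(n-1)$-dimensional complex, subdivided so that the preimage of each open vertex star has diameter less than $1/100$. For each vertex $w$ whose open star meets $\phi(M)$, choose a point $x_w$ in the preimage of that star. Let $\phi_w$ denote the barycentric coordinates of $\phi$, and let $p'(x)$ be the radial projection of $\sum_w\phi_w(x)p(x_w)$ to $S^n$. Then $p'$ is within $1/10$ of $p$, and its image lies in finitely many great $(n-1)$-spheres.

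On the other hand, the geodesic homotopy from $p$ to $p'$ keeps $\partial M_0$ out of the hemisphere centered at $-o$. Over this hemisphere $p|_{M_0}$ has degree $2$, so the image of $p'$ contains the hemisphere. This is a contradiction. Hence $\slice(M)\ge\UW(M)\ge1/100$, while $\varepsilon$ is arbitrarily small.

\medskip
\emph{Part (3).} Consider a closed orientable hyperbolic surface $\Sigma$ of genus $g$, chosen at random with respect to the Weil--Petersson measure. Two properties hold with probability tending to one as $g\to\infty$. Every pants decomposition of $\Sigma$ has total length at least $g^{8/7}$ \cite{GPY}, and $\diam(\Sigma)\le40\log g$ \cite{Mirzakhani}. Fix a surface with both properties.

Let $f$ be a slicing of $\Sigma$ with fibers of length at most $\ell$, and triangulate so that $f$ is simplicial. The fibers over the midpoints of edges cut $\Sigma$ into regular neighbourhoods of the fibers over vertices. Delete the edges of each vertex fiber one at a time, and take successively thinner neighbourhoods of what remains. The boundaries of all these neighbourhoods cut $\Sigma$ into disks, annuli, and pairs of pants. Each boundary curve is homotopic to a closed walk in one fiber that uses every edge at most twice.

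The geodesic representatives of the essential curves therefore form a pants decomposition by $3g-3$ curves of length at most $2\ell$. This gives $\slice(\Sigma)\ge g^{1/7}/6$, whereas $\FR(\Sigma)\le\diam(\Sigma)\le40\log g$.
\end{proof}

\end{document}
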